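# The fractional Yamabe problem on arbitrary asymptotically hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<\gamma<1$. We prove that the conformal infinity of every smooth asymptotically hyperbolic manifold satisfying the usual spectral condition carries a metric of constant fractional curvature $Q_\gamma$, whenever $Q_\gamma$ is defined. No Einstein, curvature or positive mass hypothesis is needed, and minimizers need not exist. More generally, we solve the critical equation for every classical self-adjoint operator with principal symbol $|\xi|^{2\gamma}$, $0<2\gamma<n$, and positive Green function.

## 1. Introduction

Let $\overline X$ be a compact connected $(n+1)$-manifold with boundary $M$ and interior $X$. A metric $g_+$ on $X$ is *asymptotically hyperbolic* if, for a boundary defining function $\rho$, the metric $\rho^2g_+$ extends smoothly to $\overline X$ with $|d\rho|=1$ on $M$. Each metric $g$ in the induced conformal class on $M$ determines $\rho$ near $M$ by $g_+=\rho^{-2}(d\rho^2+g_\rho)$, $g_0=g$. Let $H$ be the mean curvature of $M$ for $\rho^2g_+$.

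Let $0<\gamma<1$, $2\gamma<n$ and $s=n/2+\gamma$. We make the standard assumption
$$\inf\operatorname{spec}(-\Delta_{g_+})>s(n-s).\tag{1.1}$$
For $\gamma=1/2$ we also assume $H=0$, since otherwise the scattering operator has a pole at $s$.

For $f\in C^\infty(M)$, the equation $-\Delta_{g_+}u=s(n-s)u$ has a unique solution $u_f$ with
$$\rho^{s-n}u_f=f+c_{n,\gamma}Hf\rho+(\mathsf Sf)\rho^{2\gamma}+o(\rho^{2\gamma});\tag{1.2}$$
see [GZ]. The fractional conformal Laplacian is $P_\gamma=2^{2\gamma}\frac{\Gamma(\gamma)}{\Gamma(-\gamma)}\mathsf S$, and $Q_\gamma=P_\gamma1$. The *fractional Yamabe problem* of González and Qing [GQ] asks for a conformal metric $u^{4/(n-2\gamma)}g$ with constant $Q_\gamma$. Equivalently, for some $c\in\mathbb R$,
$$P_\gamma u=c\,u^{\frac{n+2\gamma}{n-2\gamma}},\qquad 0<u\in C^\infty(M).\tag{1.3}$$

### Previous results

- González and Qing [GQ] solved (1.3) when the fractional Yamabe constant is below that of the sphere, assuming $H=0$ if $\gamma>1/2$.
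- This strict inequality was verified in special geometries in [GQ], by González and Wang [GW], and by Kim, Musso and Wei [KMW]. One case is $\gamma<1/2$ with $H<0$ somewhere. Another is a non-umbilic boundary with $n\ge4$ and $R_{g_+}+n(n+1)=o(\rho^2)$. Certain umbilic boundaries are covered under stronger decay assumptions.
- Mayer and Ndiaye [MN] treated Poincaré–Einstein manifolds with $n=2$ or with locally conformally flat boundary.
- Ndiaye, Sire and Sun [NSS] treated the remaining low-dimensional Poincaré–Einstein cases and some other low-dimensional cases. They also solved the Poincaré–Einstein problem for $1<\gamma<\min(2,n/2)$, assuming a strong maximum principle.

For the Paneitz and GJMS operators, existence under positivity assumptions is due to [GM, HY, MV, MzN]. For $-\Delta_g+\psi$ with an arbitrary smooth coercive potential, it is due to Bahri and Brezis [BB] for $n\le5$ and to Chen and Ma [CM] for $n\ge6$.

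To my knowledge, (1.3) has remained open for general asymptotically hyperbolic manifolds.

### New results

**Theorem 1.** *In the setting above, (1.3) always has a solution.*

Theorem 1 rests on the following result, which holds for every order.

**Theorem 2.** *Let $(M^n,g)$ be closed and $0<2\gamma<n$. Let $P$ be an invertible, self-adjoint, classical pseudodifferential operator with principal symbol $|\xi|_g^{2\gamma}$. If its Green function is positive off the diagonal, then $Pu=u^{\frac{n+2\gamma}{n-2\gamma}}$ has a smooth positive solution.*

Whenever their Green functions exist and are positive, this covers the operators $P_\gamma$ with $1<\gamma<n/2$, $2\gamma\notin\mathbb Z$, on any asymptotically hyperbolic manifold. It also covers all self-adjoint differential operators with leading term $(-\Delta_g)^m$, $2m<n$.

Fix $0<\lambda<n$. Call a kernel $G$ on $M\times M$ *admissible* if it is symmetric, continuous and positive off the diagonal, and if, uniformly in unit vectors $v\in T_xM$ as $t\downarrow0$,
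$$G(x,\exp_xtv)=t^{-\lambda}c(x,v,t)+b(x)\log(1/t)+O(1).\tag{1.4}$$
Here $b$ is smooth, $c$ is smooth up to $t=0$, and $c(x,v,0)=1$.

**Theorem 3.** *For every admissible kernel on a closed manifold, the equation*
$$u(x)=\int_MG(x,y)\,u(y)^{\frac{2n-\lambda}{\lambda}}\,dV(y)\tag{1.5}$$
*has a continuous positive solution.*

In Section 7 we also show that Theorem 1 becomes false if one asks for a minimizer.

### Method

The key idea comes from Chen and Ma [CM]. They use a cycle of atomic measures supported on fibres of a map $M\to\mathbb R^{n-1}$, and detect it by binary-tree configurations with exactly equal local masses. Their proof uses the explicit second-order energy coefficient of a bubble, and the Yamabe theorem when this coefficient vanishes identically. Neither is available here.

We replace them by a dichotomy that requires no coefficient to be computed (Proposition 3.3). Either suitably corrected bubbles have errors no larger than their interactions, or an improved sharp inequality holds on some ball. The Bahri–Coron argument [BC] settles the first case, and the Chen–Ma cycle settles the second. As in [HY], we work with the dual functional.

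## 2. The dual problem

Put
$$q=\frac{2n}\lambda>2,\qquad p=\frac q{q-1}<2,\qquad\theta=\frac2p-1=1-\frac\lambda n.$$
If $M$ is disconnected, we declare distinct components to be at a fixed large distance. Then $G$ is comparable to $d^{-\lambda}$. We also write $G$ for the integral operator.

Let $S$ be the best constant in the Hardy–Littlewood–Sobolev (HLS) inequality
$$\iint_{\mathbb R^n\times\mathbb R^n} f(x)f(y)|x-y|^{-\lambda}\,dx\,dy\le S\|f\|_p^2.$$
Let $J=c_n(1+|y|^2)^{-n}$, with $\int J=1$. We use three known results.

- The nonnegative extremals are the multiples, translates and dilates of $J^{1/p}$ [Lb].
- Normalized maximizing sequences are precompact in $L^p$ up to translations and dilations [Ln].
- If $0\le U\in L^q(\mathbb R^n)$ is nonzero and $U=|\cdot|^{-\lambda}*U^{q-1}$, then $U^{q-1}$ is an extremal [CLO]. Consequently $\int U^q=S^{-1/\theta}$.

Any nonzero solution $0\le u\in L^q(M)$ of (1.5) is continuous and positive. Indeed, with $V=u^{q-2}\mathbf 1_{u>R}$, the function $u-G(Vu)$ is bounded. For $q\le r<\infty$, HLS gives $\|G(Vw)\|_r\le C_r\|V\|_{1/\theta}\|w\|_r$. For large $R$ the Neumann series converges in both $L^q$ and $L^r$. Hence $u$ lies in every $L^r$, and the claim follows.

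**Throughout Sections 2–6 we assume, for contradiction, that no such solution exists.**

Let $\mathcal P$ be the compact space of probability measures on $M$, with the $1$-Wasserstein distance $\mathsf d$. Let
$$\Sigma_k=\Big\{\frac1k\sum_{i=1}^k\delta_{z_i}:z_i\in M\Big\},$$
where the $z_i$ need not be distinct.

Let $\mathcal X=\{f\ge0:\|f\|_p=1\}$, with the $L^p$ topology. We identify $f$ with the measure $f^pdV\in\mathcal P$. The topology of $\mathcal X$ then becomes the $L^1$ topology on densities. Define
$$E(f)=\langle Gf,f\rangle,\qquad N(f)=\big(S/E(f)\big)^{1/\theta},\qquad W_k=\{f\in\mathcal X:N(f)<k+1\},$$
$$Tf=\big(Gf/\|Gf\|_q\big)^{q-1},\qquad D(f)=\|Gf\|_q-E(f).$$
On $\mathcal X$, the function $E$ is bounded and $D\ge0$.

**Lemma 2.1.** *Let $f_j\in\mathcal X$, with $N(f_j)$ bounded and $D(f_j)\to0$. Along a subsequence, $N(f_j)$ tends to an integer $k\ge1$ and $\mathsf d(f_j,\Sigma_k)\to0$.*

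*Proof.* Call a bounded sequence $u_j\ge0$ in $L^q$ *approximate* if $u_j-G(u_j^{q-1})\to0$ in $L^q$.

We may assume $E(f_j)\to E_0>0$. Pairing with $Gf_j/\|Gf_j\|_q$ shows that $\|f_j+Tf_j\|_p\to2$. By uniform convexity, $f_j-Tf_j\to0$. Thus $u_j=E_0^{-(q-1)/(q-2)}Gf_j$ is approximate, and $u_j^q=E_0^{-1/\theta}f_j^p+o(1)$ in $L^1$. It therefore suffices to show that every approximate sequence has a subsequence with
$$u_j^q\,dV\rightharpoonup S^{-1/\theta}\sum_{i=1}^k\delta_{z_i}\qquad\text{for some }k\ge0.$$

Since $G:L^p\to L^1$ is compact, a subsequence converges almost everywhere to a solution, which must be zero. Hence $u_j^{q-1}\to0$ in $L^1$. Suppose that $\|u_j\|_q\ge c>0$.

For $v\ge0$ put $\|v\|_*=\sup_{z,r}r^{-\lambda/2}\int_{B(z,r)}v$. Summing over dyadic annuli, as in Hedberg's argument, gives
$$Gv\le C\big(r^{n-\lambda}\mathcal Mv+r^{-\lambda/2}\|v\|_*\big),$$
where $\mathcal M$ is the maximal operator. Optimizing in $r$ yields $\|Gv\|_q\le C\|v\|_*^{2-p}\|v\|_p^{p-1}$. So there are balls with
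$$\varepsilon_j^{-\lambda/2}\int_{B(z_j,\varepsilon_j)}u_j^{q-1}\ge c',$$
and necessarily $\varepsilon_j\to0$.

Set $\tilde u_j(y)=\varepsilon_j^{\lambda/2}u_j(\exp_{z_j}\varepsilon_jy)$ for $|\varepsilon_jy|<r$, with $r$ small and fixed. Along a subsequence, $\tilde u_j^{q-1}\rightharpoonup v\ne0$ in $L^p(\mathbb R^n)$. The rescaled kernels converge to $|y-y'|^{-\lambda}$ and are dominated by a multiple of it. By Hölder's inequality, the complement of $B(z_j,R\varepsilon_j)$ contributes at most $CR^{-\lambda/2}$ to the rescaled potential on $|y|\le R/2$. Therefore $\tilde u_j\to U:=|\cdot|^{-\lambda}*v$ in $L^1_{\rm loc}$, and almost everywhere along a subsequence. Thus $v=U^{q-1}$ and $\int U^q=S^{-1/\theta}$.

Let $U_j$ be $U$ scaled back to $B(z_j,r)$ and extended by zero. This sequence is approximate: use dominated convergence in the rescaled ball $B(z_j,2r)$, and $\|U_j^{q-1}\|_1\to0$ outside it.

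Put $u_j'=(u_j-U_j)_+$. By dominated convergence, $(U_j-u_j)_+$ and $\min(U_j,u_j')$ tend to zero in $L^q$. For $t>1$ and $a,b\ge0$ we have
$$0\le(a+b)^t-a^t-b^t\le C\min(a,b)(a+b)^{t-1}.$$
It follows that $u_j^t=U_j^t+(u_j')^t+o(1)$ in $L^{q/t}$ for $t=1,q-1,q$. So $u_j'$ is approximate, and one atom of mass $S^{-1/\theta}$ has been removed. This process stops after finitely many steps. ∎

**The flow.** For $f\in\mathcal X$ solve $\dot w=\|w\|_pT(w_+)$, $w(0)=f$, in $L^p$. The field is locally Lipschitz where $w_+\neq0$, because $q>2$. Since $w(t)\ge f$ and $\|w(t)\|_p\le e^t$, the solution exists for all $t\ge0$.

Then $\Phi_tf=w/\|w\|_p$ is a continuous semiflow on $\mathcal X$, with $\dot f=Tf-\langle f^{p-1},Tf\rangle f$. Hence
$$\|\dot f\|_p\le2,\qquad\dot E\ge2D,\qquad\dot N\le-cD.\tag{2.1}$$
By Lemma 2.1, along each trajectory $N$ decreases to an integer $k\ge1$, and the trajectory approaches $\Sigma_k$ along a sequence of times tending to infinity. In particular,
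$$E\le S\ \text{ on }\mathcal X,\qquad W_0=\emptyset.\tag{2.2}$$

## 3. One bubble

### 3.1. A holomorphic reduction

Identify $\mathbb R^n$ with the sphere through $\xi(y)=(2y,1-|y|^2)/(1+|y|^2)$. Then $d\sigma=J\,dy$ is the normalized round measure. Norms and integrals of functions on the sphere refer to $\sigma$. The kernel
$$\kappa(y,y')=S^{-1}|y-y'|^{-\lambda}\big(J(y)J(y')\big)^{-1/q}$$
is a multiple of $|\xi-\xi'|^{-\lambda}$. For a bounded symmetric complex function $e(y,y')$, let $A_e$ be the operator with kernel $\kappa(1+e)$. Pairings are bilinear.

HLS says that $\langle A_0F,F\rangle\le\|F\|_p^2$ for real $F$, and that $A_01=1$. By the Funk–Hecke formula, $A_0$ acts on spherical harmonics of degree $l$ by
$$\kappa_l=\prod_{j=0}^{l-1}\frac{\lambda/2+j}{n-\lambda/2+j}.$$
These numbers strictly decrease, and $\kappa_1=p-1$.

**Lemma 3.1.** *There are $\eta_0>0$ and holomorphic maps $e\mapsto F_e\in L^\infty$ and $e\mapsto\tau(e)\in\mathbb C$ on $\{\|e\|_\infty<\eta_0\}$ with the following properties. They are real for real $e$ and equivariant under orthogonal maps, with $F_0=1$ and $\tau(0)=1$. Moreover:*

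(a) *$|F_e-1|\le\frac12$, $\int F_e^p=1$, $\langle A_eF_e,F_e\rangle=\tau(e)$, and*
$$d\tau(e)[e']=\iint\kappa\,e'\,F_e(y)F_e(y')\,d\sigma\,d\sigma.\tag{3.1}$$

(b) *If $e$ is real, $F\ge0$, $\|F-1\|_p<\eta_0$ and $\int F\xi=0$, then $\langle A_eF,F\rangle\le\tau(e)\|F\|_p^2$.*

*Proof.* We solve
$$A_eF=\tau F^{p-1}+\ell\cdot\xi,\qquad\int F^p=1,\qquad\int F\xi=0\tag{3.2}$$
for $(F,\tau,\ell)\in L^\infty\times\mathbb C\times\mathbb C^{n+1}$ near $(1,1,0)$. At $e=0$ the linearization is
$$(v,t,l)\mapsto\Big(A_0v-(p-1)v-t-l\cdot\xi,\ \ p\int v,\ \int v\xi\Big).$$
It has index zero because $A_0$ is compact on $L^\infty$. It is injective by the formula for $\kappa_l$. The holomorphic implicit function theorem gives the maps, and uniqueness gives reality and equivariance.

Pairing (3.2) with $F_e$ gives $\tau=\langle A_eF_e,F_e\rangle$. Differentiating the two constraints shows that $\langle A_eF_e,dF_e\rangle=0$. This proves (3.1).

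For (b), multiply $F$ by a constant near $1$ so that $v=F-F_e$ has mean zero. Then $v$ is orthogonal to the harmonics of degree at most one, and $\|v\|_p$ is small with $\eta_0$. By (3.2) and the inequality $t^{2/p}\ge1+\frac2p(t-1)$,
$$\tau\|F\|_p^2-\langle A_eF,F\rangle\ge\frac{2\tau}p\int\big(F^p-F_e^p-pF_e^{p-1}v\big)-\langle A_ev,v\rangle.\tag{3.3}$$

As in stability proofs such as [FZ], fix a small $\eta>0$ and split $v$ into $v_1=v\mathbf 1_{|v|\le\eta}$ and $v_2=v-v_1$. Take $\eta_0$ so small that $|F_e-1|$, $|\tau-1|$ and $|e|$ are at most $\eta$. By Taylor's formula and strict convexity, the first term on the right of (3.3) is at least
$$(p-1-C\eta)\|v_1\|_2^2+c_\eta\|v_2\|_p^p.$$

Let $A'$ be $A_0$ with its components of degrees $0$ and $1$ removed. It has $L^2$ norm $\kappa_2$ and is bounded from $L^p$ to $L^q$. Hence
$$\langle A_ev,v\rangle\le\langle A'v,v\rangle+\eta\|v\|_p^2\le(\kappa_2+3\eta)\|v_1\|_2^2+C_\eta\|v_2\|_p^2.$$
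Since $\kappa_2<p-1$ and $p<2$, the right side of (3.3) is nonnegative if first $\eta$ and then $\eta_0$ are small. ∎

### 3.2. Expansion of the reduced energy

Use normal coordinates at $z\in M$, with volume density $\omega_z$, and put
$$K_z(x,x')=|x-x'|^\lambda\,G(\exp_zx,\exp_zx')\big(\omega_z(x)\omega_z(x')\big)^{1/q}.$$
Write $x'=x+r\vartheta$ with $|\vartheta|=1$. The quantities $t/r>0$ and $v$ in (1.4) are smooth in $(z,x,\vartheta,r)$ up to $r=0$. So $K_z$ is continuous in these variables. Taylor expansion in $(x,r)$ gives
$$K_z=1+\sum_{1\le j<\lambda}e_j(z;x,x')+b(z)r^\lambda\log(1/r)+O\big((|x|+|x'|)^\lambda\big).\tag{3.4}$$
Here $e_j$ is symmetric and homogeneous of degree $j$ in $(x,x')$. The quotient $e_j/(|x|+|x'|)^j$ is bounded and depends continuously on $z$ in the supremum norm.

Let $\chi$ be a radial cutoff equal to $1$ on $|x|\le r_0$ and to $0$ on $|x|\ge2r_0$. Define
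$$e_{\varepsilon,z}(y,y')=\chi(\varepsilon y)\chi(\varepsilon y')\big(K_z(\varepsilon y,\varepsilon y')-1\big),\qquad\tau(\varepsilon,z)=\tau(e_{\varepsilon,z}).$$
We fix $r_0$ so small that $\|e_{\varepsilon,z}\|_\infty<\eta_0/2$. In a local frame, $e_{\varepsilon,z}\in L^\infty$ depends continuously on $\varepsilon>0$ and $z$.

To a function $f\ge0$ supported in $B(z,r_0)$ associate
$$F(y)=\big(\varepsilon^n\omega_z(\varepsilon y)/J(y)\big)^{1/p}f(\exp_z\varepsilon y).\tag{3.5}$$
A change of variables gives
$$\|F\|_p=\|f\|_p,\qquad E(f)=S\langle A_{e_{\varepsilon,z}}F,F\rangle.\tag{3.6}$$

**Lemma 3.2.** *There are continuous functions $a_j$ on $M$, unchanged when a constant is added to $G$, such that uniformly in $z$,*
$$\tau(\varepsilon,z)=1+\sum_{1\le j<\lambda}a_j(z)\varepsilon^j+b(z)\Lambda(\varepsilon,z)\,\varepsilon^\lambda\log(1/\varepsilon)+O(\varepsilon^\lambda),$$
*where $C^{-1}\le\Lambda\le C$.*

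*Proof.* Put $w=|y|+|y'|$. Since $A_01=1$,
$$\iint_{w>R}\kappa\,d\sigma\,d\sigma\le CR^{-n}.\tag{3.7}$$
For a small $c_0\le r_0$ and integers $m\ge0$, the functions
$$\tau_m(\zeta)=\tau\Big(\mathbf 1_{w\le2^m}\sum_{1\le j<\lambda}\zeta^je_j(z;y,y')\Big)$$
are holomorphic on $|\zeta|<c_02^{-m}$. Put $\tau_{-1}=1$ and $\psi_m=\tau_m-\tau_{m-1}$.

By (3.1) and (3.7), $|\psi_m|\le C2^{-mn}$ on this disc. By Cauchy's estimate, the Taylor coefficients satisfy $|\psi_{m,j}|\le C2^{-mn}(2^m/c_0)^j$. For $j<\lambda$, the series $a_j=\sum_m\psi_{m,j}$ therefore converges uniformly in $z$. Its terms are continuous in $z$ and depend only on the $e_i$, which do not change when a constant is added to $G$.

Choose $m_0$ with $c_0/4<2^{m_0}\varepsilon\le c_0/2$. The quantity $C2^{-mn}(2^m\varepsilon)^\lambda$ bounds
$$\Big|\psi_m(\varepsilon)-\sum_{1\le j<\lambda}\psi_{m,j}\varepsilon^j\Big|\ \text{ for }m\le m_0,\qquad\Big|\sum_{1\le j<\lambda}\psi_{m,j}\varepsilon^j\Big|\ \text{ for }m>m_0.$$
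Since $\lambda<n$, summing over $m$ gives $\tau_{m_0}(\varepsilon)=1+\sum a_j\varepsilon^j+O(\varepsilon^\lambda)$.

By (3.4), on $\{w\le2^{m_0}\}$ the kernels defining $\tau(\varepsilon,z)$ and $\tau_{m_0}(\varepsilon)$ differ by
$$b(z)\,\varepsilon^\lambda\log(1/\varepsilon)\,|y-y'|^\lambda+O\big(\varepsilon^\lambda(1+w^{\lambda'})\big)$$
for any fixed $\lambda'\in(\lambda,n)$. Elsewhere their difference is bounded. Integrate (3.1) along the segment between these two real kernels. The result follows from (3.7) and $\frac12\le F_e\le\frac32$. ∎

Let $f_{\varepsilon,z}\in\mathcal X$ be the normalization of the function corresponding under (3.5) to $F_{e_{\varepsilon,z}}\mathbf 1_{|\varepsilon y|<r_0}$. By equivariance it does not depend on the frame, and it is continuous in $(\varepsilon,z)$. For small $\varepsilon$,
$$E(f_{\varepsilon,z})=S\tau(\varepsilon,z)+O(\varepsilon^n),\tag{3.8}$$
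$$c\,\mathbf 1_{B(z,\varepsilon)}\le\varepsilon^{n/p}f_{\varepsilon,z}\le C\big(1+d(z,\cdot)/\varepsilon\big)^{-2n/p}.\tag{3.9}$$

### 3.3. The dichotomy

**Proposition 3.3.** *At least one of the following holds.*

**(A)** *$E(f_{\varepsilon,z})\ge S-C\varepsilon^\lambda$ for all $z\in M$ and all small $\varepsilon$.*

**(B)** *There is a closed ball $B_*\subset M$ such that, for each $L>0$, there is $r>0$ with*
$$E(f)+L\|f\|_1^2\le S\|f\|_p^2\tag{3.10}$$
*for all $f\ge0$ supported in a ball $B(z,r)$ with $z\in B_*$.*

*Proof.* If all $a_j$ vanish identically and $b\ge0$, then (A) holds by (3.8) and Lemma 3.2.

If some $a_j$ is not identically zero, the first such function is nonpositive by (2.2). It is then negative on a closed ball $B'$. In the remaining case, all $a_j$ vanish and $b<0$ on a closed ball $B'$. Let $B_*$ be a closed ball in the interior of $B'$.

Fix $L$, and for the rest of the proof apply the constructions of §3.2 to the admissible kernel $G+L$. The functions $a_j$ and $b$ are unchanged. So the reduced energy of this kernel satisfies
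$$\tau_L(\varepsilon,z)<1\qquad\text{for }z\in B'\text{ and small }\varepsilon.\tag{3.11}$$

Suppose (3.10) fails for $f_j\in\mathcal X$ supported in $B(z_j,r_j)$, with $z_j\in B_*$ and $r_j\to0$. In normal coordinates at $z_j$, these functions form a maximizing sequence for the Euclidean HLS inequality. Along a subsequence there are $x_j\to0$ and $\varepsilon_j\to0$ with
$$\varepsilon_j^{n/p}f_j\big(\exp_{z_j}(x_j+\varepsilon_jy)\big)\to J^{1/p}\quad\text{in }L^p(\mathbb R^n).$$

For $(t,a)$ near $0$ in $\mathbb R\times\mathbb R^n$, let $F_j^{t,a}$ correspond to $f_j$ under (3.5), with scale $e^t\varepsilon_j$, centre $\exp_{z_j}(x_j+\varepsilon_ja)$, and the frame transported from $z_j$. The rescaled transition maps converge in $C^1_{\rm loc}$ to $y\mapsto a+e^ty$. Hence, uniformly in $(t,a)$,
$$F_j^{t,a}\to F^{t,a}:=\big(e^{nt}J(a+e^ty)/J(y)\big)^{1/p}\quad\text{in }L^p(\sigma).$$

The parameter derivatives of $F^{t,a}$ at $0$ are nonzero multiples of the components of $\xi$. So $(t,a)\mapsto\int F^{t,a}\xi$ has a nondegenerate zero at $0$. By Brouwer degree, $\int F_j^{t_j,a_j}\xi=0$ for some $(t_j,a_j)\to0$.

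Lemma 3.1(b), (3.6) and (3.11) now give $E(f_j)+L\|f_j\|_1^2<S$ for large $j$, a contradiction. ∎

## 4. Several bubbles

Let $B_k\subset\mathcal P$ be the set of measures supported on at most $k$ points, with $B_0=\emptyset$. Define
$$\varphi_\varepsilon\Big(\sum\alpha_i\delta_{z_i}\Big)=\sum\alpha_if_{\varepsilon,z_i}^p\,dV\in\mathcal X.$$
This is continuous in $\varepsilon$ and $\nu\in B_k$. By (3.9), $\mathsf d(\varphi_\varepsilon\nu,\nu)\to0$ uniformly as $\varepsilon\to0$.

Consider a convex combination $\mu=\sum\alpha_i\mu_i$ of measures in $\mathcal X$. Write $\mu=f^pdV$ and $\alpha_i\mu_i=f_i^pdV$. Since the $\ell^p$ norm dominates the $\ell^2$ norm,
$$I(x,y):=f(x)f(y)-\sum_i f_i(x)f_i(y)\ge0.$$
Moreover,
$$E(\mu)=\sum\alpha_i^{1+\theta}E(\mu_i)+\iint GI.\tag{4.1}$$
Hölder's inequality gives $\sum\alpha_i^{1+\theta}N_i^{-\theta}\ge(\sum N_i)^{-\theta}$ for positive numbers $N_i$. Therefore
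$$N\Big(\sum\alpha_i\mu_i\Big)\le\sum N(\mu_i).\tag{4.2}$$

Fix $\beta$ with
$$\frac\lambda{\lambda+1}<\beta<\min(1,\lambda).\tag{4.3}$$
By Lemma 3.2 and (3.8), $E(f_{\varepsilon,z})\ge S-C\varepsilon^\beta$.

**Lemma 4.1.**

(i) *Suppose $\nu\in B_k$ has $m\ge0$ disjoint pairs of atoms, the two points of each pair being at distance at most $d$. Then for $\varepsilon\le\varepsilon_1$,*
$$N(\varphi_\varepsilon\nu)\le k+C_1k\varepsilon^\beta-c_1m\Big(\frac\varepsilon{\varepsilon+d}\Big)^\lambda.$$
*The positive constants $\varepsilon_1,C_1,c_1$ do not depend on $k,m,d,\nu$.*

(ii) *Fix $k$ and let $T_\varepsilon=\{\nu\in B_k:N(\varphi_\varepsilon\nu)\ge k\}$. For small $\varepsilon$, every $\nu\in T_\varepsilon$ has exactly $k$ atoms. Their weights tend uniformly to $1/k$ as $\varepsilon\to0$.*

(iii) *In case (A) there is $k$ such that $T_\varepsilon=\emptyset$ for all small $\varepsilon$.*

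*Proof.* (i) By (4.2), it suffices to prove for two atoms $z_1,z_2$ at distance at most $d$ that
$$E(\varphi_\varepsilon\nu)\ge2^{-\theta}S-C\varepsilon^\beta+c\big(\varepsilon/(\varepsilon+d)\big)^\lambda.$$
If one weight is below $1/4$, this follows from (4.1) and strict convexity of $\alpha^{1+\theta}$.

Otherwise take $x\in B(z_1,\varepsilon)$ and $y\in B(z_2,\varepsilon)$. By (3.9), the vectors
$$a=\varepsilon^{n/p}\big(f_1(x),f_2(x)\big),\qquad a'=\varepsilon^{n/p}\big(f_1(y),f_2(y)\big)$$
lie in $[0,C]^2$, with $a_1\ge c$ and $a_2'\ge c$. On this compact set, $|a|_p|a'|_p-a\cdot a'$ is positive. Indeed, equality would force $a_2=a_1'=0$, and then $a\cdot a'=0$.

So $I\ge c\varepsilon^{-2n/p}$ on the product of the two balls, where also $G\ge c(\varepsilon+d)^{-\lambda}$. Since $2n-2n/p=\lambda$, the claim follows from (4.1).

(ii) By (4.1), measures in $T_\varepsilon$ satisfy $\sum\alpha_i^{1+\theta}\le k^{-\theta}+o(1)$. The left side attains its minimum $k^{-\theta}$ only at $k$ equal weights.

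(iii) Fix $k$, then a large $R=R(k)$, and let $\varepsilon$ be small. Suppose $\nu\in T_\varepsilon$. By (ii), all its weights are at least $1/(2k)$. By (i) with $m=1$, its atoms are more than $R\varepsilon$ apart.

For $i\ne j$ and $(x,y)\in B(z_i,\varepsilon)\times B(z_j,\varepsilon)$, (3.9) gives
$$\varepsilon^{2n/p}I(x,y)\ge ck^{-2/p}-CkR^{-2n/p}\ge\tfrac c2k^{-2/p}.$$
These $k(k-1)$ products of balls are disjoint, and $G$ has a positive lower bound. By (4.1) and (A),
$$E(\varphi_\varepsilon\nu)\ge k^{-\theta}\big(S-C\varepsilon^\lambda+c'(k-1)\varepsilon^\lambda\big),$$
with $C,c'$ independent of $k$. For large $k$ this means $N(\varphi_\varepsilon\nu)<k$, a contradiction. ∎

## 5. Homology classes, and case (A)

Homology and cohomology have coefficients in $\mathbb Z/2$.

The open subset $B_k^\circ=B_k\setminus B_{k-1}$ of $B_k$ is a manifold. The set $Y_k=\Sigma_k\cap B_k^\circ$ is the space of unordered configurations of $k$ distinct points. Equalizing the weights defines a bundle $\pi:B_k^\circ\to Y_k$, whose fibres are open simplices.

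Let $Z\subset Y_k$ be a properly embedded submanifold without boundary, and put $\hat Z=\pi^{-1}(Z)$. For every compact $T\subset B_k^\circ$ there is a fundamental class $[\hat Z]\in H_*(B_k,B_k\setminus T)$, compatible with enlarging $T$. By excision, $B_k$ may be replaced by any open neighbourhood of $T$.

By Lemma 4.1(i), for small $\varepsilon$ the map $\varphi_\varepsilon$ sends $(B_k,B_{k-1})$ into $(W_k,W_{k-1})$. Taking $T=T_\varepsilon$, we define
$$\{Z\}_\varepsilon=(\varphi_\varepsilon)_*[\hat Z]\in H_*(W_k,W_{k-1}).$$

For $\eta>0$ put
$$\mathcal U=\{\mu\in\mathcal P:\mathsf d(\mu,\Sigma_k)<\eta\},\qquad\mathcal O=\{\nu\in B_k^\circ:\mathsf d(\nu,\pi\nu)<\eta/4\}.$$
The symmetric product $\Sigma_k$ is a finite polyhedron, hence an absolute neighbourhood retract. Fix a retraction $\mathsf r$ onto $\Sigma_k$ from a neighbourhood in $\mathcal P$. We always take $\eta$ so small that $\mathsf r$ is defined on $\mathcal U$. By compactness,
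$$\sup_{\mu\in\mathcal U}\mathsf d(\mu,\mathsf r\mu)\to0\quad\text{as }\eta\to0.\tag{5.1}$$
For fixed $\eta$ and small $\varepsilon$, we have $T_\varepsilon\subset\mathcal O$, and $\mathsf d(\varphi_\varepsilon\nu,\nu)<\eta/4$ on $B_k$.

**Lemma 5.1.** *Fix $k$ and $\eta$. For all small $\varepsilon$, if $\{Z\}_\varepsilon=0$ then*
$$(\varphi_\varepsilon|_{\mathcal O})_*[\hat Z]=0\quad\text{in }H_*(\mathcal U\cap\mathcal X,\ \mathcal U\cap W_{k-1}).$$

*Proof.* For $0<\eta'<1$ consider the open subsets of $\mathcal X$
$$V=W_{k-1}\cup(\mathcal U\cap\mathcal X),\qquad V'=W_{k-1}\cup\{N<k+\eta',\ \mathsf d(\cdot,\Sigma_k)<\eta/2\}.$$
By Lemma 2.1, $D$ has a positive lower bound where $k\le N\le k+\frac12$ and $\mathsf d(\cdot,\Sigma_k)\ge\eta/2$. By (2.1), trajectories have bounded speed for $\mathsf d$. So a trajectory that passes from distance $\eta/2$ to distance $\eta$ within these levels lowers $N$ by a fixed positive amount. For small $\eta'$, trajectories starting in $V'$ therefore stay in $V$.

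Every trajectory starting in $W_k$ enters $V'$, by the remark after (2.1). Hence each compact subset of $W_k$ is carried into $V$ by $\Phi_t$ for large $t$.

For small $\varepsilon$ we have $\varphi_\varepsilon(\mathcal O)\subset V'$. Represent $[\hat Z]$ by a relative cycle $\mathfrak z$ in $\mathcal O$. Suppose $\varphi_\varepsilon\mathfrak z$ bounds a chain in $W_k$ modulo $W_{k-1}$. For large $t$, $\Phi_t\varphi_\varepsilon\mathfrak z$ then bounds in $V$ modulo $W_{k-1}$. The flow homotopy from $\varphi_\varepsilon\mathfrak z$ to $\Phi_t\varphi_\varepsilon\mathfrak z$ takes place in the pair $(V,W_{k-1})$. So the class vanishes in $H_*(V,W_{k-1})$, and excision finishes the proof. ∎

The next proposition is the argument of Bahri and Coron [BC] in our setting.

**Proposition 5.2.** *For each $k\ge1$, $\{Y_k\}_\varepsilon\ne0$ for all small $\varepsilon$.*

*Proof.* Fix $z_0\in M$, and let $Y'\subset Y_k$ consist of the configurations containing $z_0$. It has codimension $n$.

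*Step 1: some $\Omega\in H^n(\Sigma_k)$ restricts on $Y_k$ to the Poincaré dual of $Y'$.*

Collapse the complement of a small ball $B$ about $z_0$. This gives a map $M\to S^n$, and hence a map from $\Sigma_k$ to the infinite symmetric product $SP^\infty(S^n)$. By the Dold–Thom theorem [Ha, §4.K], this space is a $K(\mathbb Z,n)$ whose $\pi_n$ is generated by $S^n$.

Pull back its mod $2$ fundamental class. We obtain a class on $\Sigma_k$ relative to $SP^k(M\setminus B)$, or equivalently relative to $SP^k(M\setminus\{z_0\})$. Its restriction to $(Y_k,Y_k\setminus Y')$ has value $1$ on each transverse disc obtained by moving one point over $\overline B$ while the others stay outside $\overline B$. Every component of $Y'$ meets such a disc. So this restriction is the Thom class of $Y'$.

*Step 2: if $\{Y_k\}_\varepsilon=0$, then $\{Y'\}_\varepsilon=0$.*

By Step 1, $\pi^*\Omega\cap[\hat Y_k]=[\hat Y']$. For $\nu\in\mathcal O$, the segment from $\varphi_\varepsilon\nu$ to $\pi\nu$ lies in $\mathcal U$. So $\mathsf r\varphi_\varepsilon$ and $\pi$ are homotopic as maps $\mathcal O\to\Sigma_k$. Naturality of the cap product gives
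$$(\varphi_\varepsilon|_{\mathcal O})_*[\hat Y']=\mathsf r^*\Omega\cap(\varphi_\varepsilon|_{\mathcal O})_*[\hat Y_k].$$
The right side vanishes by Lemma 5.1.

*Step 3: $\{Y'\}_\varepsilon\ne0$, by induction on $k$.*

For $k=1$ this is the class of a point in $H_0(W_1,\emptyset)$, by (2.2).

Let $k\ge2$. The quotient of $M^{k-1}\times\Delta^{k-2}$ by permutations is a finite polyhedron mapping onto $B_{k-1}$. The preimage of $B_{k-2}$ is a subpolyhedron, and its complement maps homeomorphically onto $B^\circ_{k-1}$. Summing the top simplices gives a relative cycle $\mathfrak z$ in $(B_{k-1},B_{k-2})$ with local degree one at each point of $B_{k-1}^\circ$.

Let $\mathfrak{cz}$ be its linear cone with vertex $\delta_{z_0}$. The map $(t,\nu)\mapsto t\delta_{z_0}+(1-t)\nu$ is a homeomorphism over $\hat Y'$, and its other values lie in $B_{k-1}$. So $\mathfrak{cz}$ represents $[\hat Y']$.

Its boundary $\mathfrak z+\mathfrak c\partial\mathfrak z$ is a cycle in $B_{k-1}$. This cycle has local degree one at every point of $B_{k-1}^\circ$ whose support omits $z_0$, and so by density at every point of $B_{k-1}^\circ$. It therefore represents $[\hat Y_{k-1}]$.

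Thus the boundary map of the triple $(W_k,W_{k-1},W_{k-2})$ sends $\{Y'\}_\varepsilon$ to $\{Y_{k-1}\}_\varepsilon$, which is nonzero by the induction hypothesis. ∎

In case (A), Lemma 4.1(iii) gives $\{Y_k\}_\varepsilon=0$ for some $k$ and all small $\varepsilon$. So case (A) is impossible.

## 6. Case (B)

The tree manifold and the fibre cycle below are those of Chen and Ma [CM]. We realize the cycle as the zero set of a transverse section.

Let $k$ be a large power of two. Let $\mathcal V\to Y_k$ be the vector bundle whose fibre over $\{z_1,\dots,z_k\}$ consists of the maps $\{z_1,\dots,z_k\}\to\mathbb R^{n-1}$ with sum zero. It has rank $(n-1)(k-1)$. A map $h:M\to\mathbb R^{n-1}$ defines the section
$$s_h=\Big(h(z_i)-\frac1k\sum_jh(z_j)\Big)_i.$$

### Step 1: the tree manifold

Work in a chart inside $B_*$. Take the complete binary tree with $k$ leaves. Assign a vector $v_I\in S^{n-1}$ to each of its $k-1$ internal vertices. To each leaf assign the point
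$$\sum_{I\text{ ancestor of the leaf}}\pm\,r_*20^{-\operatorname{depth}I}\,v_I.$$
Here $r_*$ is small, and the sign records which child of $I$ leads to the leaf.

Two leaves that branch at depth $j$ are at a distance between $\frac{36}{19}r_*20^{-j}$ and $\frac{40}{19}r_*20^{-j}$. So the configuration determines its clusters. The difference of the means of the two child clusters of $I$ is $2r_*20^{-\operatorname{depth}I}v_I$, which recovers $v_I$ smoothly.

The automorphism group of the tree has order $2^{k-1}$ and acts freely on $(S^{n-1})^{k-1}$. The quotient therefore embeds as a compact submanifold $\mathcal C\subset Y_k$ of dimension $(n-1)(k-1)$.

Let $h_0$ consist of the first $n-1$ coordinates of the chart. The section $s_{h_0}|_{\mathcal C}$ vanishes exactly when every $v_I$ is $(0,\dots,0,\pm1)$. These $2^{k-1}$ choices form one orbit. The zero is nondegenerate, because the section is an injective linear function of the first $n-1$ components of the $v_I$.

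Thus $\mathcal V|_{\mathcal C}$ has mod $2$ Euler number one. Every section of it that is transverse to zero has an odd number of zeros.

### Step 2: a class that vanishes

Triangulate $M$ smoothly. Let $h:M\to\mathbb R^{n-1}$ be affine on simplices, with generic values at the vertices. Each fibre of $h$ meets each $n$-simplex in at most a segment. So there is $L_0$ such that, for all large $k$, each fibre is covered by $k/2$ open sets of diameter at most $L_0/k$. By compactness, there is $\eta_k>0$ such that the same holds for every subset of $M$ whose image under $h$ has diameter at most $2\eta_k$.

Choose a smooth section of $\mathcal V$ within $\eta_k$ of $s_h$, transverse to zero both on $Y_k$ and on $\mathcal C$. Let $Z$ be its zero set. By Step 1,
$$Z\text{ meets }\mathcal C\text{ transversally in an odd number of points.}\tag{6.1}$$

Each configuration in $Z$ is covered by $k/2$ sets of diameter at most $L_0/k$. Assign each point to one such set and pair the points within each set. This leaves at most $k/2$ points unpaired. So there are at least $k/4$ disjoint pairs at distance at most $L_0/k$.

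By (4.3) we can choose $t$ with $1/\beta<t<\lambda/(\lambda-\beta)$. Put $\varepsilon_k=k^{-t}$. As $k\to\infty$,
$$k\varepsilon_k^\beta\to0,\qquad k\varepsilon_k\to0,\qquad(k\varepsilon_k)^\lambda/\varepsilon_k^\beta\to\infty.$$
By Lemma 4.1(i), we can therefore fix $k$ so large that:

- $\varphi_\varepsilon$ maps $(B_k,B_{k-1})$ into $(W_k,W_{k-1})$ for every $\varepsilon\le\varepsilon_k$;
- $\varphi_{\varepsilon_k}(\hat Z)\subset W_{k-1}$.

For $\varepsilon<\varepsilon_k$, the set $T=\bigcup_{\varepsilon\le\varepsilon'\le\varepsilon_k}T_{\varepsilon'}$ is a compact subset of $B_k^\circ$. The maps $\varphi_{\varepsilon'}$ form a homotopy of maps of pairs $(\hat Z,\hat Z\setminus T)\to(W_k,W_{k-1})$ ending in $W_{k-1}$. Hence
$$\{Z\}_\varepsilon=0\qquad\text{for all }\varepsilon\le\varepsilon_k.\tag{6.2}$$

### Step 3: a barrier

Choose $r_1>0$ and an open neighbourhood $\mathcal T$ of $\mathcal C$ in $Y_k$ on which distinct points of a configuration are more than $4r_1$ apart. For $\{z_i\}\in\mathcal T$, let $\chi_i$ be a fixed radial cutoff centred at $z_i$, equal to $1$ on $B(z_i,r_1)$ and supported in $B(z_i,2r_1)$. Put
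$$\vartheta_i=\chi_i+\frac1k\Big(1-\sum_j\chi_j\Big).$$
These functions form a partition of unity.

For $\mu\in\mathcal U$ with $\mathsf r\mu=\{z_i\}\in\mathcal T$, define
$$\Psi(\mu)=\sum_i\Big(\int\vartheta_i\,d\mu\Big)\delta_{z_i}.$$
By (5.1), for small $\eta$ the measure $\mu$ charges each $B(z_i,r_1)$. So $\Psi$ is a continuous map from an open subset of $\mathcal U$ into $B_k^\circ$. The set $\mathcal S=\Psi^{-1}(\mathcal C)$ is closed in $\mathcal U$. It consists of the measures with $\mathsf r\mu\in\mathcal C$ and $\int\vartheta_i\,d\mu=1/k$ for all $i$.

A measure of $B_k$ in the domain of $\Psi$ has exactly one atom in each $B(z_i,r_1)$, so $\Psi$ preserves its weights. Since $\mathsf r$ fixes $\Sigma_k$, it follows that
$$\mathcal S\cap B_k=\mathcal C.\tag{6.3}$$

**Lemma 6.1.** *For small $\eta$, $\mathcal S\cap W_{k-1}=\emptyset$.*

*Proof.* Let $C_0$ bound $G$ at distances at least $2r_1$. Apply (B) with $L=kC_0+1$, obtaining a radius $r\le r_1$. Suppose that $\mu=f^pdV\in\mathcal S$ and $E(f)>Sk^{-\theta}$.

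Put $t_j=r(1-2^{-j-1})$ for $j\ge0$, and let $m_j$ be the mass of $\mu$ outside $\bigcup_iB(z_i,t_j)$. By (5.1), $m_0$ is as small as we wish when $\eta$ is small.

Fix $j$. Let $f_i=f\mathbf 1_{B(z_i,t_{j+1})}$ for $1\le i\le k$, and let $f_0=f-\sum_{i\ge1}f_i$. We estimate the remaining terms in the expansion of $E(f)$.

- The interactions between distinct $f_1,\dots,f_k$ total at most $kC_0\sum_{i\ge1}\|f_i\|_1^2$.
- The part $f_i'=f\mathbf 1_{B(z_i,t_j)}$ is at distance at least $r2^{-j-2}$ from the support of $f_0$. Therefore
$$2\langle Gf_i',f_0\rangle\le C(2^j/r)^\lambda\|f_i\|_1\|f_0\|_p\le\|f_i\|_1^2+C(2^j/r)^{2\lambda}m_j^{2/p}.$$
- By HLS, $E(f_0)$ and $\langle G(f_i-f_i'),f_0\rangle$ are at most $Cm_j^{2/p}$.

For $i\ge1$, the mass constraint gives $\|f_i\|_p^p\le1/k$, and hence $\|f_i\|_p^2\le k^{-\theta}\|f_i\|_p^p$. By (3.10), there is a constant $A>1$, independent of $j$, $f$ and $\eta$, with
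$$E(f)\le Sk^{-\theta}\big(1-m_{j+1}+A^{j+1}m_j^{1+\theta}\big).\tag{6.4}$$

Our assumption on $E(f)$ now gives the De Giorgi recursion $m_{j+1}\le A^{j+1}m_j^{1+\theta}$. If $m_0^\theta\le A^{-1-1/\theta}$, induction gives $m_j\le m_0A^{-j/\theta}$. Then $A^{j+1}m_j^{1+\theta}\to0$. Letting $j\to\infty$ in (6.4) yields $E(f)\le Sk^{-\theta}$, a contradiction. ∎

### Step 4: the contradiction

Fix such an $\eta$. Pull back by $\Psi$ the Thom class of $\mathcal C$ in $B_k^\circ$. Since $\mathcal S$ is closed in $\mathcal U$, excision gives a class
$$\Theta\in H^{2k+n-2}(\mathcal U,\mathcal U\setminus\mathcal S).$$
Its degree equals $\dim\hat Z$. By Lemma 6.1, inclusion maps $(\mathcal U\cap\mathcal X,\mathcal U\cap W_{k-1})$ into $(\mathcal U,\mathcal U\setminus\mathcal S)$. So (6.2) and Lemma 5.1 give, for small $\varepsilon$,
$$\big\langle\Theta,(\varphi_\varepsilon|_{\mathcal O})_*[\hat Z]\big\rangle=0.\tag{6.5}$$

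We now compute this pairing directly. Let $T'$ be a compact neighbourhood of $\mathcal C$ in $\mathcal O$. By (6.3), the closure of $\mathcal O\setminus T'$ is a compact subset of the open set $\mathcal U\setminus\mathcal S$. For small $\varepsilon$, the segments from $\nu$ to $\varphi_\varepsilon\nu$ therefore give a homotopy from the inclusion to $\varphi_\varepsilon$, as maps
$$\big(\mathcal O,\ \mathcal O\setminus(T'\cup T_\varepsilon)\big)\to(\mathcal U,\ \mathcal U\setminus\mathcal S).$$
So we may replace $\varphi_\varepsilon$ by the inclusion in (6.5).

For $\nu\in B_k^\circ$ near $\mathcal C$ and $0\le t\le1$, let $\Psi_t(\nu)$ have the points of $\mathsf r((1-t)\pi\nu+t\nu)$, each carrying the weight of the nearby atom of $\nu$. Then $\Psi_0$ is the identity and $\Psi_1=\Psi$. Also $\Psi_t^{-1}(\mathcal C)=\mathcal C$, because $\Psi_t$ preserves weights and fixes measures with equal weights.

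Hence $\Theta$ restricts on $\mathcal O$ to the Thom class of $\mathcal C$. The pairing in (6.5) is therefore the mod $2$ intersection number of $\hat Z$ and $\mathcal C$, which is $1$ by (6.1).

This contradiction rules out case (B) and **proves Theorem 3.** ∎

## 7. Applications to operators

### Proof of Theorem 2

Put $\lambda=n-2\gamma$. The inverse $P^{-1}$ is classical of order $-2\gamma$, with principal symbol $|\xi|^{-2\gamma}$. Its kernel is smooth off the diagonal and has the following standard description near it [Ta, Ch. 7].

- A symbol term of degree $-2\gamma-j>-n$ contributes a kernel homogeneous of degree $j-\lambda$ in $x-y$, smooth in $x$ and in the direction.
- A term of degree $-n$ contributes $b(x)\log(1/|x-y|)+O(1)$.
- A remainder of order less than $-n$ has a bounded kernel.

The leading term is a positive constant times $d^{-\lambda}$. So a positive multiple of the Green function is admissible. After multiplying the solution from Theorem 3 by a constant, we obtain a continuous $u>0$ with $u=P^{-1}(u^{q-1})$.

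The operator $P^{-1}$ gains $2\gamma$ derivatives in the Hölder–Zygmund scale, and $t\mapsto t^{q-1}$ is smooth for $t>0$. Hence $u$ is smooth. ∎

### Proof of Theorem 1

The operator $P=P_\gamma$ is real, self-adjoint and classical, with principal symbol $|\xi|^{2\gamma}$. For $\gamma\ne1/2$ see [JS, GZ, Gu]. For $\gamma=1/2$ and $H=0$, it is the Dirichlet-to-Neumann map of a Schrödinger operator with smooth coefficients on $\overline X$ [CG], and so has the same properties.

Put $\mathcal L=-\Delta_{g_+}-s(n-s)$.

**Lemma 7.1.** *Let $v\in C^2(X)$ satisfy $v\not\equiv0$, $\mathcal Lv\ge0$ and $\liminf_{\rho\to0}\rho^{s-n}v\ge0$. Then $v\ge c\rho^s$ near $M$ for some $c>0$.*

*Proof.* A supersolution with compactly supported negative part is nonnegative: test with that part and use (1.1). Apply this to $v+\eta u_1$, where $u_1$ has boundary datum $1$ in (1.2), and let $\eta\downarrow0$. We get $v\ge0$, and then $v>0$ by the strong maximum principle.

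We have $\mathcal L\rho^t=\big(t(n-t)-s(n-s)\big)\rho^t+O(\rho^{t+1})$. So $w=\rho^s+\rho^{s+1/2}$ satisfies $\mathcal Lw\le0$ on a collar $\{\rho\le\rho_0\}$. Choose $c>0$ with $v>cw$ on $\{\rho=\rho_0\}$. The same test on the collar gives $v+\eta u_1-cw\ge0$. Let $\eta\downarrow0$. ∎

Apply the lemma to $u_f$. By (1.2), and because $\Gamma(-\gamma)<0$, for smooth $f$ we obtain
$$f\ge0,\quad f\not\equiv0,\quad f(x)=0\quad\Longrightarrow\quad Pf(x)<0.\tag{7.1}$$
In particular, off the diagonal $P$ has kernel $-\mathcal K$, where $\mathcal K$ is symmetric and $0\le\mathcal K\le Cd^{-n-2\gamma}$.

If a smooth function $f$ vanishes to second order at $x$, then $Pf(x)=-\int\mathcal K(x,y)f(y)\,dV(y)$. Indeed, cutoffs of $f$ to shrinking balls about $x$ tend to zero in $C^t$ for $2\gamma<t<2$. Apply this to $f=(u-u(x))^2$ and integrate in $x$:
$$\langle Pu,u\rangle=\frac12\iint\mathcal K(x,y)\big(u(x)-u(y)\big)^2+\int Q_\gamma u^2.\tag{7.2}$$
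This identity extends to $H^\gamma(M)$.

By (7.2), the lowest eigenvalue $\lambda_1$ of $P$ has a nonnegative eigenfunction $\phi$. It is smooth, and positive by (7.1). Testing with the negative part also shows that $(P+t)^{-1}$ preserves nonnegativity for $t>-\lambda_1$.

*If $\lambda_1=0$,* then $\phi$ solves (1.3) with $c=0$.

*If $\lambda_1<0$,* then for small $\eta$ the functions $\eta\phi$ and $\phi/\eta$ are a subsolution and a supersolution of $Pu=-u^{q-1}$. For large $t$, the map $u\mapsto(P+t)^{-1}(tu-u^{q-1})$ is monotone between them. Iteration gives a solution lying between them, which is smooth by elliptic regularity.

*If $\lambda_1>0$,* the Green function $G$ is nonnegative, and it is positive near the diagonal. Suppose $G(x,y)=0$ for some $x\ne y$. Let $\chi$ be a cutoff equal to $1$ near $y$, supported in a small ball away from $x$. Then $f=(1-\chi)G(\cdot,y)$ satisfies the hypotheses of (7.1). Hence
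$$0=\big(PG(\cdot,y)\big)(x)=Pf(x)-\int\mathcal K(x,z)\chi(z)G(z,y)\,dV(z)<0,$$
which is absurd. So $G>0$, and Theorem 2 applies. ∎

### Minimizers need not exist

The fractional Yamabe constant is the infimum of $\langle P_\gamma f,f\rangle/\|f\|_q^2$ over smooth $f>0$.

**Proposition 7.2.** *For each $n\ge2$ there is an asymptotically hyperbolic metric on the ball $B^{n+1}$, with $H=0$, such that for every $\gamma\in(0,1)$ condition (1.1) holds and the fractional Yamabe constant is not attained.*

*Proof.* Let $g_{\mathbb H}$ be the hyperbolic metric and $t$ the hyperbolic distance to the origin. Put
$$\phi=1-\tfrac12\operatorname{sech}^2t,\qquad g_+=\phi^{4/(n-1)}g_{\mathbb H}.$$
The function $\phi$ is smooth on the closed ball and equals $1+O(\rho^2)$. So $H=0$, and the geodesic defining functions of the two metrics for the round boundary metric agree up to a factor $1+O(\rho^2)$. Also
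$$\Delta_{\mathbb H}\phi=\operatorname{sech}^2t\,\big(n+\operatorname{sech}^2t-2\tanh^2t\big)>0.$$

For compactly supported $u$, and $v=\phi u$, we have
$$\int|\nabla u|^2\,dV_{g_+}=\int\Big(|\nabla v|^2+\frac{\Delta_{\mathbb H}\phi}\phi v^2\Big)dV_{\mathbb H}\ge\frac{n^2}4\int v^2\,dV_{\mathbb H}\ge\frac{n^2}4\int u^2\,dV_{g_+}.$$
This proves (1.1).

Let $f>0$, so that $u_f>0$. The same conformal change gives $(\mathcal L_{\mathbb H}+W)(\phi u_f)=0$, where
$$W=\frac{\Delta_{\mathbb H}\phi}\phi+s(n-s)\big(1-\phi^{4/(n-1)}\big)>0.$$
Lemma 7.1, applied on hyperbolic space to $u_f^{\mathbb H}-\phi u_f$, gives $\mathsf S_{\mathbb H}f>\mathsf Sf$. Thus $P_\gamma f>P_\gamma^{\mathbb H}f$ pointwise.

Every quotient is therefore strictly larger than the fractional Yamabe constant of the round sphere. The infimum never exceeds that constant [GQ; KMW, Proposition B], so it is not attained. ∎

## References

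[BB] A. Bahri, H. Brezis, *Non-linear elliptic equations on Riemannian manifolds with the Sobolev critical exponent*, in Topics in Geometry, Birkhäuser, 1996.

[BC] A. Bahri, J.-M. Coron, *On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain*, Comm. Pure Appl. Math. 41 (1988).

[CG] S.-Y. A. Chang, M. d. M. González, *Fractional Laplacian in conformal geometry*, Adv. Math. 226 (2011).

[CLO] W. Chen, C. Li, B. Ou, *Classification of solutions for an integral equation*, Comm. Pure Appl. Math. 59 (2006).

[CM] H. Chen, L. Ma, *Positive solutions of Yamabe-type equations with general potentials*, arXiv:2610.34417.

[FZ] A. Figalli, Y. R.-Y. Zhang, *Sharp gradient stability for the Sobolev inequality*, Duke Math. J. 171 (2022).

[GM] M. Gursky, A. Malchiodi, *A strong maximum principle for the Paneitz operator and a non-local flow for the Q-curvature*, J. Eur. Math. Soc. 17 (2015).

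[GQ] M. d. M. González, J. Qing, *Fractional conformal Laplacians and fractional Yamabe problems*, Anal. PDE 6 (2013).

[Gu] C. Guillarmou, *Meromorphic properties of the resolvent on asymptotically hyperbolic manifolds*, Duke Math. J. 129 (2005).

[GW] M. d. M. González, M. Wang, *Further results on the fractional Yamabe problem: the umbilic case*, J. Geom. Anal. 28 (2018).

[GZ] C. R. Graham, M. Zworski, *Scattering matrix in conformal geometry*, Invent. Math. 152 (2003).

[Ha] A. Hatcher, *Algebraic Topology*, Cambridge University Press, 2002.

[HY] F. Hang, P. Yang, *Q-curvature on a class of manifolds with dimension at least 5*, Comm. Pure Appl. Math. 69 (2016).

[JS] M. Joshi, A. Sá Barreto, *Inverse scattering on asymptotically hyperbolic manifolds*, Acta Math. 184 (2000).

[KMW] S. Kim, M. Musso, J. Wei, *Existence theorems of the fractional Yamabe problem*, Anal. PDE 11 (2018); arXiv:1603.06617.

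[Lb] E. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983).

[Ln] P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The limit case, part 2*, Rev. Mat. Iberoamericana 1 (1985).

[MN] M. Mayer, C. B. Ndiaye, *Fractional Yamabe problem on locally flat conformal infinities of Poincaré–Einstein manifolds*, arXiv:1701.05919.

[MV] S. Mazumdar, J. Vétois, *Existence results for the higher-order Q-curvature equation*, Calc. Var. Partial Differential Equations 63 (2024).

[MzN] S. Mazumdar, C. B. Ndiaye, *Barycenter technique for the higher order Q-curvature equation*, arXiv:2603.06249.

[NSS] C. B. Ndiaye, Y. Sire, L. Sun, *Uniformization theorems: between Yamabe and Paneitz*, arXiv:1911.02680.

[Ta] M. Taylor, *Partial Differential Equations II*, Springer, 1996.
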